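\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Periods of automorphic forms and the Weyl barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate oscillatory integrals of automorphic functions along horocycles, circles and curves equidistant from a geodesic. On every hyperbolic surface of finite area we obtain a power saving over the Weyl exponent. This improves the bounds of Good and of Bernstein and Reznikov for Fourier coefficients of cusp forms on general Fuchsian groups, and the bound of Flaminio, Forni and Tanis for twisted horocycle integrals. It also gives a sub-Weyl bound for a family of $L$-functions of degree four. The main tool is a differencing method for exponential sums over a lattice in $\mathrm{PSL}_2(\R)$.
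\end{abstract}

\section{Introduction}

The transformation law of an automorphic form controls its behavior near the real axis. In \cite{BC}, Bettin and Conrey use the law for $\sum d(n)e^{2\pi inz}$ to derive Voronoi's formula, an exact formula for the mean square of $\zeta(\frac12+it)$, and reciprocity relations for cotangent sums. In the background lie the Lindel\"of hypothesis and the question of how much cancellation a transformation law can force. For a cusp form the period function is absent, and the question makes sense for any Fuchsian group of finite covolume.

Many of the known answers are cases of a single estimate. Take a horocycle, a circle, or a curve equidistant from a geodesic, and on it an arc of length about $T$ which runs at height about $1/T$ above the real axis. Average an automorphic function along the arc against a non-trivial character. The average is expected to be $O(T^{-1/2+\varepsilon})$, and the estimate in question is $O(T^{-1/6+\varepsilon})$. For Hecke's integral this is Good's Weyl-type bound $L(\frac12+it,f)\ll t^{1/3+\varepsilon}$ \cite{Go2}.

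The improvements of the exponent $\frac16$ that we know of all use arithmetic. For Fourier coefficients there are the Rankin--Selberg method and Deligne's theorem. For $L(\frac12+it,f)$ on the modular group a sub-Weyl bound was obtained by Holowinsky, Munshi, Sharma and Streipel \cite{HMSS}; see also the earlier preprint \cite{Mu}, and \cite{HMQ} for shorter sums. In this paper we show that $\frac16$ can be improved for every lattice and for all three kinds of curve. There are three applications.

The first concerns a cusp form of weight $k$ on a general Fuchsian group. Good \cite{Go1} proved in 1981 that its Fourier coefficients are $O(n^{k/2-1/6+\varepsilon})$ if $k>2$. Bernstein and Reznikov \cite{BR} reached the corresponding exponent for Maass forms, and Reznikov \cite{Re} reached it for expansions around an interior point. We lower the exponent for Fourier coefficients in both cases, and for the Taylor coefficients of holomorphic forms.

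The second is to the horocycle flow on a compact surface. Twisted ergodic integrals of length $T$ were bounded with a power saving by Venkatesh \cite{Ve}, and by $T^{5/6+\varepsilon}$ by Flaminio, Forni and Tanis \cite{FFT}. We show that $\frac56$ is not the true exponent on any such surface.

The third is to the central value of the Rankin--Selberg convolution of a fixed newform with an anticyclotomic character of a quadratic field. When the archimedean parameter $t$ of the character grows, the conductor is about $t^4$ and the Weyl-type bound is $t^{2/3+\varepsilon}$ (see \cite{BJN}). We obtain $t^{2/3-\delta}$. Lattices without cusps are needed here, since the relevant period may lie on a Shimura curve.

The proof has two parts. We first cut the arc into about $T^{1/3}$ pieces, move the pieces to a common position by elements of the lattice, and apply Cauchy's inequality. This is a geometric form of Jutila's method \cite{Ju}, and it is close to an argument of Kaufman \cite{Ka}. It gives the exponent $\frac16$. As in \cite{HMQ}, any cancellation among the off-diagonal terms gives more.

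The difficulty is that these terms lead to a sum over $X$ lattice elements with a phase of size $X^2$, which is far beyond the range of equidistribution theorems. Moreover, a general lattice has no additive structure to which van der Corput's method could be applied. We split a short block off each element, as Bourgain and Dyatlov do in their work on Fourier decay \cite{BD}. Then, as in Vinogradov's method, we use H\"older's inequality and the pigeonhole principle to make the phases attached to many blocks almost cancel. This divides the phase by a large power of the length of the block. The key point is a lower bound, which comes from the poles of the M\"obius maps and shows that the phase does not disappear altogether. The step can therefore be repeated until equidistribution applies.

The resulting saving is extremely small, and we have not computed it. We treat arcs with base point in a compact set, and we do not improve the bound of \cite{HMSS} or any bound for $\zeta(s)$.

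\section{Statement of results}

Let $G=\mathrm{PSL}_2(\R)$ act by M\"obius maps, and put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
a(r)=\begin{pmatrix}r^{1/2}&0\\0&r^{-1/2}\end{pmatrix},\qquad
n^-(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
Let $\Gamma$ be a lattice in $G$. We write $C_b^\infty(\Gamma\backslash G)$ for the smooth functions which are bounded together with all their Lie derivatives. This space contains the lifts of holomorphic and Maass cusp forms.

\begin{theo}\label{main}
There is $\delta>0$, depending only on the spectral gap of $\Gamma\backslash\Hy$, with the following property. Let $F\in C_b^\infty(\Gamma\backslash G)$, let $(h_s)$ be a one-parameter subgroup of $G$ which does not fix the point $0$, and let $\lambda\in\R\setminus\{0\}$ and $S>0$. Then, for $T\geq1$,
\begin{equation}\label{period}
\int_0^S F\big(g_0h_sa(1/T)\big)e^{-i\lambda Ts}\,ds\ll T^{-\frac16-\delta},
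\end{equation}
uniformly for $g_0$ in compact subsets of $G$.
\end{theo}

The arc lies on a horocycle, a circle or an equidistant curve according as $h_s$ is parabolic, elliptic or hyperbolic. The next two theorems hold with the same $\delta$.

\begin{theo}\label{coef}
Let $f$ be a holomorphic cusp form of even weight $k$ for $\Gamma$. For any $z_0\in\Hy$, the coefficients of
\[
(1-w)^{-k}f\Big(\frac{z_0-\overline{z_0}w}{1-w}\Big)=\sum_{n\geq0}c_nw^n
\]
satisfy $c_n\ll n^{\frac k2-\frac16-\delta}$ for $n\geq1$. If $\infty$ is a cusp of width one, and $f(z)=\sum a_ne^{2\pi inz}$, then
\[
a_n\ll n^{\frac k2-\frac16-\delta}.
\]
Likewise, a Maass cusp form $\sqrt y\sum b_nK_{ir}(2\pi|n|y)e^{2\pi inx}$ has $b_n\ll|n|^{\frac13-\delta}$.
\end{theo}

\begin{theo}\label{horo}
Let $\Gamma\backslash G$ be compact, let $F$ be smooth and let $\lambda\in\R\setminus\{0\}$. Then, uniformly in $g\in G$ and $T\geq1$,
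\[
\int_0^TF(gn(t))e^{-i\lambda t}\,dt\ll T^{\frac56-\delta}.
\]
\end{theo}

Now let $E$ be a quadratic field and let $\chi$ be a unitary character of $\A_E^\times/E^\times\A_\Q^\times$. Its archimedean component is $(z/\overline z)^t$ with $t\in\Z$ if $E$ is imaginary. If $E$ is real, it is $|z_1/z_2|^{it}$ with $t\in\R$, up to a sign character.

\begin{theo}\label{lfun}
There is an absolute constant $\delta'>0$ with the following property. Let $\pi$ be generated by a holomorphic newform of even weight $k\geq2$ and trivial character, and let $\pi_E$ be its base change to $E$. If the conductor of $\chi$ divides an ideal $\mathfrak c$, then
\[
L(\tfrac12,\pi_E\otimes\chi)\ll_{\pi,E,\mathfrak c}(1+|t|)^{\frac23-\delta'}.
\]
\end{theo}

\section{Lattice points and dissections}

This section contains the facts about $\Gamma$ that we need. An element $\gamma\in G$ with $\gamma(0)\neq\infty$ has coordinates $(\alpha,r,\theta)$, defined by
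\[
\gamma=n(\alpha)a(r)n^-(\theta),\qquad\text{so that}\qquad\gamma(\xi)=\alpha+\frac{r\xi}{1+\theta\xi}.
\]
If $g=n(u)a(v)n^-(b)$, then $\gamma g$ has coordinates
\begin{equation}\label{mult}
\Big(\alpha+\frac{ru}{1+u\theta},\ \frac{rv}{(1+u\theta)^2},\ g^*(\theta)\Big),\qquad g^*(z):=b+\frac{vz}{1+uz}.
\end{equation}
Here $g^*$ is the M\"obius map given by the transpose of $g$.

\begin{lemma}\label{count}
Let $\Lambda=g_1^{-1}\Gamma g_2$, with $g_1,g_2$ in a fixed compact set, and let $Z\geq1$. Consider the $\gamma\in\Lambda$ for which $(\alpha,Zr,\theta)$ lies in a fixed compact set $\mathcal B\subset\R\times\R_{>0}\times\R$.

\emph{(a)} There are $O(1+\ell Z)$ of them with $\theta$ in a given interval of length $\ell$. The same is true with $\alpha$ in place of $\theta$.

\emph{(b)} There is $\eta\in(0,1]$, depending only on the spectral gap, such that for Lipschitz $V$ supported in $\mathcal B$,
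\[
\frac1Z\sum_{\gamma\in\Lambda}V(\alpha,Zr,\theta)=c_\Gamma\iiint V(\alpha,R,\theta)\frac{d\alpha\,dR\,d\theta}{R^2}+O\big(Z^{-\eta}\|V\|_{\mathrm{Lip}}\big).
\]
\end{lemma}

\begin{proof}
If $|\theta_1-\theta_2|\leq1/Z$, then $\gamma_1\gamma_2^{-1}$ is bounded. If $|\alpha_1-\alpha_2|\leq1/Z$, then $\gamma_1^{-1}\gamma_2$ is bounded. Hence (a) follows from discreteness.

Part (b) is the usual deduction of counting from mixing \cite{EM}. Multiplying $\gamma$ on both sides by elements within $\epsilon$ of the identity moves $(\alpha,Zr,\theta)$ by $O(\epsilon)$. Average over such elements with smooth weights and unfold. Up to $O(\epsilon\|V\|_{\mathrm{Lip}})$, the left side becomes $Z^{-1}$ times the integral of $V$ against a matrix coefficient of two bump functions on $\Gamma\backslash G$, with respect to the Haar measure $d\alpha\,dr\,d\theta/r^2$. By exponential mixing \cite{Ra}, this coefficient is $c_\Gamma+O(\epsilon^{-C}Z^{-\eta'})$ on the support of $V$, where $C$ is absolute and $\eta'>0$ depends only on the gap. Take $\epsilon$ to be a small negative power of $Z$.
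\end{proof}

The next lemma takes the place of the Farey dissection.

\begin{lemma}\label{dissect}
There is a finite set $\mathcal H\subset G$, depending only on $\Gamma$, with the following property. Let $g_1$ lie in a fixed compact set and let $K$ be large. Up to a null set, $[0,1]$ (and likewise $[-2,2]$) is a disjoint union of intervals $I$, each equipped with some $\gamma_I\in g_1^{-1}\Gamma\mathcal H$ such that
\[
r\asymp|I|,\qquad r\leq1/K,\qquad|\theta|\leq\tfrac1{100},\qquad I\subset\gamma_I([-2,2]).
\]
For $X\geq K$, the intervals with $r\leq1/X$ have total length $O((K/X)^{1/2})$.
\end{lemma}

\begin{proof}
Fix disjoint embedded horoball neighborhoods of the cusps, if there are any. Let $\mathcal K\subset\Gamma\backslash G$ be the compact set lying over the points within distance $10$ of their complement. Select the maximal dyadic intervals $I=[\alpha_I,\alpha_I+|I|)$ with $|I|\leq1/(2K)$ and $\Gamma g_1n(\alpha_I)a(|I|)\in\mathcal K$. If $\Gamma\mathcal H$ is a fine enough net in $\mathcal K$, then multiplying $n(\alpha_I)a(|I|)$ on the right by an element close to the identity gives the required $\gamma_I$.

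Let $X\geq8K$, and suppose that $\alpha$ lies in no selected interval of length greater than $2/X$. Then the vertical segment from $\alpha+i/(4K)$ to $\alpha+2i/X$ lies in one of the disjoint horoballs obtained by lifting the cusp neighborhoods and applying $g_1^{-1}$. The point $\alpha+i$ has bounded depth in each of these. Hence, for large $K$, this horoball has a finite base point and diameter $d\ll1$. Also $d\geq1/(4K)$, and the base point is within $O(\sqrt{d/X})$ of $\alpha$. There are $O(1/d)$ relevant horoballs with diameter in $[d,2d]$. Summing $(dX)^{-1/2}$ over dyadic $d$ gives the last assertion, and letting $X\to\infty$ shows that almost every point is covered.
\end{proof}

Since the intervals are disjoint, any one element occurs as $\gamma_I$ only $O(1)$ times. We will also use Lemma~\ref{dissect} for the transpose of $\Gamma$, so we add to $\mathcal H$ the inverse transposes of the finite set belonging to that lattice. With $g_0$ as in Theorem~\ref{main}, put
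\[
\Lambda_h=g_0^{-1}\Gamma h\qquad(h\in\mathcal H).
\]

\section{Exponential sums over a lattice}\label{sums}

Here we develop the differencing method. Fix a real polynomial $Q$ of degree at most two which is positive on $[-1,2]$, and let $4D$ be its discriminant as a quadratic polynomial. For $\gamma$ with $\alpha\in[-1,2]$ we have
\begin{equation}\label{Qg}
Q_\gamma(\xi):=\frac{Q(\gamma\xi)}{\gamma'(\xi)}=\frac{(1+x\xi)^2-Dy^4\xi^2}{y^2},
\end{equation}
where
\[
x=\theta+\frac{rQ'(\alpha)}{2Q(\alpha)},\qquad y=\sqrt{\frac r{Q(\alpha)}}.
\]
We write $P(\gamma)=(x,y)$. Let $g=n(u)a(v)n^-(b)$. From $Q_{\gamma g}=(Q_\gamma)_g$ we find that $P(\gamma g)=\T_gP(\gamma)$, where
\begin{equation}\label{Tg}
\T_g(x,y)=\Big(b+v\,\frac{x(1+ux)-Duy^4}{(1+ux)^2-Du^2y^4},\ \frac{\sqrt v\,y}{\sqrt{(1+ux)^2-Du^2y^4}}\Big).
\end{equation}

Let $X$ be large, and set
\[
m=10^7,\qquad L=2m+20,\qquad\mu=\frac1{10L},\qquad J=X^{\eta/(100m)}.
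\]
Thus $J^{m+10}\leq X^{\eta/50}$. Fix $y_*\in(0,1]$ with $|D|y_*^4\leq1$.

A \emph{weight at scale $Z$} is a function $W(\gamma)=\mathbf 1_{\theta\in\mathcal I}\,V(\alpha,Zr,\theta)$. Here $\mathcal I\subset[-2,2]$ is an interval, $V$ has supremum and Lipschitz constant $O(1)$, and $V$ vanishes unless $Zr\asymp1$ and $\alpha$ is within $O(1/Z)$ of $[-\frac12,\frac32]$.

A \emph{phase} is a function $\Phi(x,y)=\sum_\nu c_\nu(x)y^\nu$ which is holomorphic on a neighborhood of the polydisc $|x|\leq4$, $|y|\leq y_*$, is $O(X^4)$ on the polydisc, and is real at real points. Its normalized coefficients at scale $Z$, and their weights, are
\[
f_0=c_0',\quad w_0=2;\qquad f_\nu=Z^{-\nu/2}c_\nu,\quad w_\nu=\nu\quad(1\leq\nu\leq40).
\]
Its \emph{size} is $\sigma=\max_{\nu\leq40}\|f_\nu\|$, where $\|\cdot\|$ is the supremum on $|z|\leq4$. We call $\Phi$ \emph{tame} if, for some $\nu$ with $\|f_\nu\|=\sigma$, there are a real $u_0$ with $|u_0|\leq\frac1{50}$ and a polynomial $\Pi$ of degree at most $L$ such that
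\[
\Big\|f_\nu(z)-(1+u_0z)^{-w_\nu}\,\Pi\Big(\frac z{1+u_0z}\Big)\Big\|\leq\frac\sigma J.
\]
In that case the largest coefficient of $\Pi$ is $\asymp\sigma$. Factoring $\Pi$ shows that, for this $\nu$,
\begin{equation}\label{remez}
|f_\nu(x)|\geq\sigma J^{-1/10}
\end{equation}
for all $x\in[-3,3]$ outside at most $L$ intervals of length $O(J^{-\mu})$.

We study the sums
\[
\s=\frac1Z\sum_{\gamma\in\Lambda_h}W(\gamma)e^{i\Phi(P(\gamma))}\qquad(h\in\mathcal H),
\]
for which Lemma~\ref{count}(a) gives the trivial bound $\s\ll1$.

\begin{prop}\label{weyl}
There is $c>0$, depending only on $\eta$, such that $\s\ll X^{-c}$ whenever $Z\geq X^{1/2}$ and $\Phi$ is tame of size $J\leq\sigma\leq X^3$.
\end{prop}

The proof rests on two lemmas. The first treats small phases.

\begin{lemma}\label{base}
If $Z\geq X^{1/4}$ and $\Phi$ is tame of size $J\leq\sigma\leq J^{m+7}$, then $\s\ll J^{-\mu}$.
\end{lemma}

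\begin{proof}
Put $Y=y\sqrt Z\asymp1$. By Cauchy's estimates, and since $x=\theta+O(1/Z)$,
\[
\Phi(x,y)=\Psi(\theta,Y)+O(J^{-1}),\qquad\Psi(\theta,Y):=c_0(\theta)+\sum_{1\leq\nu\leq40}f_\nu(\theta)Y^\nu.
\]
The first and second derivatives of $\Psi$ are $O(\sigma)$. Smooth the cutoff in $\theta$ at scale $1/J$, using Lemma~\ref{count}(a), and apply Lemma~\ref{count}(b). This replaces $\s$ by the corresponding integral, with error $O(J^{-1}+\sigma Z^{-\eta})=O(J^{-1})$. For fixed $\alpha$, we are left with the integral of $e^{i\Psi}$ against a bounded Lipschitz function over a bounded rectangle in the $(\theta,Y)$-plane.

If \eqref{remez} holds at $\theta$, then one of $\partial_\theta\Psi$ and $\partial_Y\Psi$ is a polynomial in $Y$ of degree at most $40$ having a coefficient of modulus at least $\sigma J^{-1/10}$. It follows that $|\nabla\Psi|\geq\sigma J^{-1/5}$ outside a set of area $O(J^{-\mu}+J^{-1/400})$.

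Divide the rectangle into squares of side $J^{2/5}/\sigma\leq J^{-3/5}$, discarding a boundary strip. On each square $\Psi$ is affine, and the amplitude is constant, up to $O(J^{-1/5})$. If the square contains a point where $|\nabla\Psi|\geq\sigma J^{-1/5}$, then the mean of $e^{i\Psi}$ over it is $O(J^{-1/5})$. The other squares have total area $O(J^{-\mu})$.
\end{proof}

The second lemma makes the phase much smaller while shortening the sum only a little. The constants implied in the definitions of weight and phase may change each time it is used, but it will be used only a bounded number of times.

\begin{lemma}\label{step}
Let $Z\geq X^{1/4}J^4$ and let $\Phi$ be tame of size $\sigma>0$. Then
\[
|\s|^{2m}\ll J^{-\mu}+\sup|\s'|,
\]
where $\s'$ runs over sums of the same kind, at a scale $Z'\geq ZJ^{-4}$, whose phase is tame of size
\[
\sigma J^{-m-6}\leq\sigma'\leq\sigma J^{-100}.
\]
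\end{lemma}

\begin{proof}
\emph{Splitting off a block.} Apply Lemma~\ref{dissect} to the transpose of $\Gamma$, with $K=J^2$ and with $g_1$ the inverse transpose of $h$, and then transpose back. This divides $[-2,2]$ into intervals $I$, each carrying a \emph{block} $g=n(u)a(v)n^-(b)\in h'^{-1}\Gamma h$ with
\[
h'\in\mathcal H,\qquad|u|\leq\tfrac1{100},\qquad|I|\asymp v\leq J^{-2},\qquad I\subset g^*([-2,2]).
\]
Blocks are counted with their multiplicity, which is bounded. We keep those with $v\geq J^{-4}$. The rest of $[-2,2]$ consists of $O(J^4)$ intervals of total length $O(1/J)$.

When $\theta(\gamma)\in I$, write $\gamma=\gamma_1g$ with $\gamma_1\in\Lambda_{h'}$. By Lemma~\ref{count}(a),
\begin{equation}\label{split}
\s=\frac1Z\sum_g\sum_{\gamma_1\in\Lambda_{h'}}U_g(\gamma_1)+O(J^{-1}),\qquad U_g(\gamma_1)=W_g(\gamma_1)e^{i\Phi(\T_gP(\gamma_1))},
\end{equation}
where $W_g(\gamma_1)=\mathbf 1_{\theta(\gamma_1g)\in I}W(\gamma_1g)$. By \eqref{mult}, $W_g$ is a weight at any scale $\asymp Zv$, so each block contributes $O(v)$. By \eqref{Tg}, $\T_g$ maps the polydisc into its interior, so $\Phi\circ\T_g$ is a phase.

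Discard the blocks for which \eqref{remez} fails at $x=b$; they contribute $O(J^{-\mu})$. Put $\Delta=J^{-1/2}$. Sort the remaining blocks into classes $\Omega$ by fixing $h'$ and requiring
\[
\frac1{2R}<v\leq\frac1R,\qquad u=u_0+\Delta\beta,\quad0\leq\beta<1,
\]
where $R=2^jJ^2\leq J^4$ and $u_0\in\Delta\Z$. The classes with $|\Omega|<\Delta RJ^{-\mu}$ contribute $O(J^{-\mu}\log J)$ in all, and we discard them too. If $g$ is chosen uniformly from any other class, Lemma~\ref{count}(a) shows that
\begin{equation}\label{spread}
\mathrm{Prob}(|\beta-\beta_0|\leq\ell)\ll J^\mu\ell\qquad(\beta_0\in\R,\ \ell\geq J^{-1/2}).
\end{equation}
Since $\sum_\Omega|\Omega|/R\ll1$, it suffices to fix one such class, put $Z'=Z/R$, and bound
\[
\s_\Omega=\frac1{Z'}\sum_{\gamma_1\in\Lambda_{h'}}\E_{g\in\Omega}U_g(\gamma_1).
\]

\emph{The effect on the phase.} On the polydisc we have
\[
\T_g(x,y)=\Big(g^*(x)+O(|y|^4),\ \frac{\sqrt v\,y}{1+ux}\big(1+O(|y|^4)\big)\Big),
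\]
and the first component stays within $O(v)$ of $b$. Substitute this in the terms $c_\nu(x)y^\nu$ with $\nu\leq40$; the later terms do not affect the coefficients of order at most $40$. By Cauchy's estimates, the normalized coefficients of $\Phi\circ\T_g$ at scale $Z'$ are
\begin{equation}\label{coefg}
\kappa_\nu(1+uz)^{-w_\nu}f_\nu(g^*z)+O(\sigma/Z'^2),
\end{equation}
where $\kappa_0=v$ and $\kappa_\nu=(Rv)^{\nu/2}$ for $\nu\geq1$. For each $\nu$, the number $\kappa_\nu$ has constant order of magnitude on $\Omega$, and $J^{-4}\ll\kappa_\nu\leq1$.

Introduce the variable $\zeta=\Delta z/(1+u_0z)$. The image of $|z|\leq4$ contains the disc $|\zeta|\leq\Delta$ and lies in $|\zeta|\leq5\Delta$. Now \eqref{coefg} equals
\[
(1+u_0z)^{-w_\nu}q_{\nu,g}(\zeta)+O(\sigma J^{-m-10}),
\]
where
\[
q_{\nu,g}(\zeta)=\kappa_\nu(1+\beta\zeta)^{-w_\nu}f_\nu\Big(b+\frac{v\zeta}{\Delta(1+\beta\zeta)}\Big).
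\]
This function is holomorphic on the much larger disc $|\zeta|\leq\frac12$. There it is $O(\sigma)$, and more precisely
\begin{equation}\label{pole}
q_{\nu,g}(\zeta)=\kappa_\nu\big(f_\nu(b)(1+\beta\zeta)^{-w_\nu}+O(\sigma J^{-3/2})\big).
\end{equation}

\emph{Differencing.} For $\mathbf g=(g_1,\dots,g_m)\in\Omega^m$, record the first $204$ Taylor coefficients of each of the $41$ functions $\sum_jq_{\nu,g_j}$, to precision $\sigma J^{-101}$. This partitions $\Omega^m$ into at most $N=J^{2\cdot10^6}$ cells. Choose $\mathbf g$ uniformly in $\Omega^m$, and then choose $\mathbf g'=(g_{m+1},\dots,g_{2m})$ uniformly in the cell of $\mathbf g$. Then $\mathbf g'$ is also uniform in $\Omega^m$.

Only $O(Z')$ elements $\gamma_1$ contribute to $\s_\Omega$. H\"older's inequality, followed by Cauchy's inequality over the cells, gives
\begin{equation}\label{holder}
\begin{split}
|\s_\Omega|^{2m}&\ll\frac1{Z'}\sum_{\gamma_1}\Big|\E_{\mathbf g}\prod_{j\leq m}U_{g_j}(\gamma_1)\Big|^2\\
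&\leq\E_{\mathbf g,\mathbf g'}\ \frac1{Z'}\sum_{\gamma_1}\prod_{j\leq m}U_{g_j}(\gamma_1)\overline{U_{g_{m+j}}(\gamma_1)}.
\end{split}
\end{equation}
The inner expression is a sum $\s'$ at scale $Z'$. Its phase is $\Phi'=\sum_{j\leq2m}\epsilon_j\,\Phi\circ\T_{g_j}$, where $\epsilon_j=1$ for $j\leq m$ and $\epsilon_j=-1$ otherwise. The normalized coefficients of $\Phi'$ are
\begin{equation}\label{new}
(1+u_0z)^{-w_\nu}q_\nu(\zeta)+O(\sigma J^{-m-10}),\qquad q_\nu=\sum_{j\leq2m}\epsilon_jq_{\nu,g_j}.
\end{equation}
The first $204$ Taylor coefficients of $q_\nu$ are $O(\sigma J^{-101})$, and the tail is $O(\sigma\Delta^{204})$ for $|\zeta|\leq5\Delta$. Hence $\sigma'\leq\sigma J^{-100}$.

\emph{The lower bound.} Call $(\mathbf g,\mathbf g')$ good if
\begin{enumerate}
\item[(i)] within each of the two tuples the numbers $\beta_j$ are $J^{-2\mu}$-separated;
\item[(ii)] there is $j_0\leq m$ such that $|\beta_{j_0}-\beta_j|>J^{-1/2}$ for all $j>m$.
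\end{enumerate}
By \eqref{spread}, (i) fails with probability $O(J^{-\mu})$. If the tuples were independent, (ii) would fail with probability $O(J^{m(\mu-1/2)})=O(J^{-m/3})$. The cells of probability less than $1/(NJ)$ have total probability at most $1/J$. On the other cells, our distribution is at most $NJ$ times the independent one. So (ii) fails with probability $O(J^{-1}+NJ^{1-m/3})=O(J^{-1})$. The pairs which are not good therefore contribute $O(J^{-\mu})$ to \eqref{holder}.

Take a good pair, and let $\nu$ be the index in \eqref{remez}. Put
\[
p(\beta)=\prod_{j\neq j_0}(\beta-\beta_j)=\sum_{l<2m}p_l\beta^l.
\]
By (i), at most one of its roots is at distance less than $\frac12J^{-2\mu}$ from $\beta_{j_0}$. By (ii), it follows that
\[
|p(\beta_{j_0})|\gg J^{-1/2-4m\mu}\geq J^{-7/10}.
\]
Write $q_\nu(\zeta)=\sum d_l\zeta^l$. Since $w_\nu\geq1$, the numbers $\binom{-w_\nu}l$ are non-zero, and \eqref{pole} gives
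\[
\sum_{l<2m}p_l\binom{-w_\nu}l^{-1}d_l=\kappa_\nu(g_{j_0})\Big(f_\nu(b_{j_0})\,p(\beta_{j_0})+O(\sigma J^{-3/2})\Big).
\]
By \eqref{remez} the first term in the parentheses is $\gg\sigma J^{-4/5}$ in modulus, so it dominates the error. Thus $|d_l|\gg\sigma J^{-5}$ for some $l<2m$. Cauchy's estimate on $|\zeta|\leq\Delta$, together with \eqref{new}, yields
\[
\sigma'\gg\sigma J^{-5}\Delta^{2m}=\sigma J^{-m-5}.
\]

Finally, on $|\zeta|\leq5\Delta$ each of the $41$ functions $q_\nu$ differs from its Taylor polynomial of degree $L$ by $O(\sigma\Delta^L)=O(\sigma J^{-m-10})=O(\sigma'J^{-5})$. By \eqref{new}, $\Phi'$ is tame.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weyl}]
Apply Lemma~\ref{step} as long as the size exceeds $J^{m+7}$. The size then never falls below $J$. The number of steps is at most $1+3\log X/(100\log J)$, which is bounded in terms of $\eta$. The scale stays above $X^{1/2-12/100}J^{-4}\geq X^{1/4}J^4$. At the end Lemma~\ref{base} applies.
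\end{proof}

\section{A large sieve inequality}

We now use Proposition~\ref{weyl} to show that the functions
\[
\psi_\gamma(\xi)=\exp\Big(\frac{iTy^2\xi}{1+x\xi}\Big),\qquad(x,y)=P(\gamma),
\]
are closer to orthogonal than the sizes of their inner products alone imply.

\begin{prop}\label{sieve}
There is $\delta_0>0$, depending only on $\eta$, with the following property. Let $T^{1/3}\leq X\leq T^{3/4}$. Let $\mathcal A$ be the set of $\gamma\in\Lambda_h$ with $-\frac14\leq\alpha\leq\frac54$, $\frac1{2X}<r\leq\frac1X$ and $|\theta|\leq\frac1{100}$. Then, for large $T$ and all complex $b_\gamma$,
\[
\int_{-2}^2\Big|\sum_{\gamma\in\mathcal A}b_\gamma\psi_\gamma(\xi)\Big|^2d\xi\ll\Big(1+\frac{X^{3/2-\delta_0}}{T^{1/2}}\Big)\sum_{\gamma\in\mathcal A}|b_\gamma|^2.
\]
\end{prop}

\begin{proof}
Put $H=T/X$, so that $X^{1/3}\leq H\leq X^2$. Let $\rho\geq J^{-1/10}$ be a small negative power of $X$, to be chosen later; below, $C$ denotes absolute constants. Fix a smooth $\omega\geq\mathbf 1_{[-2,2]}$ supported in $[-3,3]$. We must bound the norm of the matrix
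\[
\mathcal G(\gamma,\gamma_1)=\int\omega(\xi)e^{i\phi(\xi)}d\xi,\qquad\phi(\xi)=\frac{Ty^2\xi}{1+x\xi}-\frac{Ty_1^2\xi}{1+x_1\xi}.
\]
We have
\[
\phi'(\xi)=T\Big(\frac y{1+x\xi}+\frac{y_1}{1+x_1\xi}\Big)\frac{(y-y_1)+(yx_1-y_1x)\xi}{(1+x\xi)(1+x_1\xi)}.
\]
This is $H$ times a smooth function $\asymp1$, times a linear function whose maximum modulus on $[-3,3]$ is $\gg|x-x_1|$. The first derivative test, applied away from the zero of the linear function, gives $\mathcal G\ll(1+H|x-x_1|)^{-1/2}$. By Lemma~\ref{count}(a), the entries with $|x-x_1|\leq2\rho$ have absolute row and column sums $O(1+\rho^{1/2}XH^{-1/2})$.

Suppose that $|x-x_1|\geq\rho$. At a stationary point $\xi_0\in[-4,4]$ we have $y=y_0(1+x\xi_0)$ and $y_1=y_0(1+x_1\xi_0)$ for some $y_0\asymp X^{-1/2}$. Hence
\[
y_1x-yx_1=y_0(x-x_1),\qquad\phi(\xi_0)=T\frac{(y-y_1)^2}{x-x_1},\qquad|\phi''(\xi_0)|\asymp H|x-x_1|.
\]
Multiply $\mathcal G$ by a smooth cutoff which is $0$ for $|x-x_1|\leq\rho$ and $1$ for $|x-x_1|\geq2\rho$. By stationary phase, the product is $H^{-1/2}M+O(\rho^{-C}H^{-1})$, where
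\[
M(\gamma,\gamma_1)=A(\gamma,\gamma_1)\exp\Big(iT\frac{(y-y_1)^2}{x-x_1}\Big).
\]
The amplitude $A$ is the cutoff times $\omega(\xi_0)(2\pi H/|\phi''(\xi_0)|)^{1/2}e^{\pm i\pi/4}$, and it is zero if there is no such stationary point. It is $O(\rho^{-1/2})$, and its Lipschitz constant in $(x,y\sqrt X)$ is $O(\rho^{-C})$. Thus
\begin{equation}\label{gram}
\|\mathcal G\|\ll1+\rho^{1/2}XH^{-1/2}+\rho^{-C}XH^{-1}+H^{-1/2}\|M\|.
\end{equation}

Choose a weight $W_0\geq\mathbf 1_{\mathcal A}$ at scale $X$, supported in $|\theta|\leq\frac1{50}$, and define $M(\gamma,\gamma_1)$ by the same formula on its support. Then
\begin{equation}\label{four}
\|M\|^4\leq\sum_{\gamma_1,\gamma_2\in\mathcal A}\Big|\sum_{\gamma\in\Lambda_h}W_0(\gamma)M(\gamma,\gamma_1)\overline{M(\gamma,\gamma_2)}\Big|^2.
\end{equation}
The $O(\rho^3X^2)$ pairs with $|x_1-x_2|\leq\rho^3$ contribute $O(\rho X^4)$.

For any other pair, the amplitude in the inner sum is $\rho^{-C}$ times a weight, and the oscillating factor is $e^{i\Phi}$ with
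\[
\Phi(x,y)=T\frac{(y-y_1)^2}{x-x_1}-T\frac{(y-y_2)^2}{x-x_2}.
\]
The coefficient of $y^2$ is $T(x_1-x_2)/((x-x_1)(x-x_2))$. To remove the poles, split off one block as in \eqref{split}. For each block $g$ that contributes, $b$ is at distance at least $\rho/2$ from $x_1$ and $x_2$. Hence $\Phi\circ\T_g$ is holomorphic near the polydisc, and it is $O(T/\rho)=O(X^4)$.

Compute its normalized coefficients at scale $Z=Xv$ as in \eqref{coefg}. Up to errors $O(H\rho^{-2}J^{-2})$, the functions $f_1$ and $f_2$ are constant multiples of $(1+uz)^{-1}$ and $(1+uz)^{-2}$, and all the others vanish. Moreover $\|f_2\|\gg H\rho^3$, while $\|f_1\|,\|f_2\|\ll H/\rho$. Since $\rho\geq J^{-1/10}$, the errors are $O(\sigma J^{-3/2})$. Therefore the phase is tame, and $J\leq\sigma\leq X^3$.

Apply Proposition~\ref{weyl} to each block, and use $\sum_gv\ll1$. Decreasing $c$ if necessary, we find that the inner sum in \eqref{four} is $O(\rho^{-C}X^{1-c})$. So
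\[
\|M\|^4\ll X^4\big(\rho+\rho^{-C}X^{-2c}\big).
\]
Take $\rho=X^{-4\delta_0}$ with $\delta_0$ small enough. Then \eqref{gram} gives the proposition.
\end{proof}

\section{The period integral}

We can now bound the integral \eqref{period}.

\begin{proof}[Proof of Theorem~\ref{main}]
The flow satisfies $\frac d{ds}h_s(z)=Q(h_s(z))$, where $Q$ is a real polynomial of degree at most two with $Q(0)\neq0$. We may cut $[0,S]$ into short pieces, reverse $s$, conjugate $h_s$ by a diagonal matrix, rescale $T$ and take complex conjugates. These operations move $g_0$ within a compact set and replace $F$ by a fixed translate or its conjugate. So we may assume that $\lambda=1$, that $Q>0$ on $[-1,2]$, and that $h_s(0)$ runs once over $[0,1]$. We may also assume that $T$ is large and $\delta_0\leq\frac1{100}$.

Dissect $[0,1]$ by Lemma~\ref{dissect}, with $g_1=g_0$ and $K=T^{(1+\delta_0)/3}$. The intervals with $r\leq T^{-3/4}$ contribute $O(T^{-1/5})$. Group the others according to $h\in\mathcal H$ and a dyadic range $\frac1{2X}<r\leq\frac1X$, where $K\leq X\leq T^{3/4}$. Each group contains $O((KX)^{1/2})$ intervals. Its elements $\gamma=\gamma_I$ lie in the set $\mathcal A$ of Proposition~\ref{sieve} and have bounded multiplicity.

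On $I$ substitute $h_s(0)=\gamma(\xi)$, so that $\xi$ runs over a subinterval of $[-2,2]$ and $ds=d\xi/Q_\gamma(\xi)$. By \eqref{Qg},
\[
s=s_\gamma+\frac{y^2\xi}{1+x\xi}+O(X^{-3})
\]
for a constant $s_\gamma$, and the derivative of the error is also $O(X^{-3})$. Since $T\leq X^3$, the factor $e^{-iTs}$ is $\overline{\psi_\gamma(\xi)}$ times a function of bounded variation.

The element $\gamma^{-1}h_s$ sends $0$ to $\xi$, with derivative $Q_\gamma(\xi)/Q(0)$. Since $h_s$ has bounded coordinates, \eqref{mult} shows that the third coordinate of $\gamma^{-1}h_s$ is $O(X)$. Also $g_0\gamma\in\Gamma h$ and $n^-(b)a(1/T)=a(1/T)n^-(b/T)$. Therefore
\[
F\big(g_0h_sa(1/T)\big)=F\Big(h\,n(\xi)\,a\Big(\frac{Q_\gamma(\xi)}{Q(0)T}\Big)\Big)+O(X/T).
\]
The error is $O(T^{-1/4})$. We have $Q_\gamma\asymp X$, so Mellin inversion in the diagonal variable, with a fixed smooth cutoff, expresses the main term as
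\[
\int_\R\widetilde F(\xi,\tau)\big(Q_\gamma(\xi)/X\big)^{i\tau}d\tau,\qquad\widetilde F(\xi,\tau)\ll(1+|\tau|)^{-3}.
\]
The function $\widetilde F$ is the same for all intervals of the group. Hence the group contributes
\[
\ll T^{-1/4}+\frac1X\int_\R\frac{d\tau}{(1+|\tau|)^2}\int_{-2}^2\Big|\sum_Iv_{I,\tau}(\xi)\psi_{\gamma_I}(\xi)\Big|\,d\xi,
\]
where each $v_{I,\tau}$ has supremum and total variation $O(1)$.

Replace $v_{I,\tau}$ by the Fej\'er mean of order $\lceil T\rceil$ of its Fourier series on $[-2,2]$. The error in $L^1$ is $O(T^{-1}\log T)$, and the $j$-th coefficient is $O(1/(1+|j|))$. Apply Cauchy's inequality and Proposition~\ref{sieve} for each $j$. The contribution of the group is then
\[
\begin{split}
&\ll T^{-1/4}+\frac{(KX)^{1/4}}X\Big(1+\frac{X^{3/4-\delta_0/2}}{T^{1/4}}\Big)\log T\\
&\ll\Big(K^{-1/2}+(K/T)^{1/4}K^{-\delta_0/2}\Big)\log T\ll T^{-\frac16-\frac{\delta_0}{12}}\log T.
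\end{split}
\]
There are $O(\log T)$ groups, so the theorem holds with $\delta=\delta_0/13$.
\end{proof}

\section{Coefficients, horocycles and $L$-functions}

It remains to deduce the three applications.

\begin{proof}[Proof of Theorem~\ref{coef}]
Let $F(g)=(f|_kg)(i)$. Then
\[
a_n=e^{2\pi}n^{k/2}\int_0^1F\big(n(s)a(1/n)\big)e^{-2\pi ins}ds,
\]
and Theorem~\ref{main} gives the bound for $a_n$. For a Maass form, integrate at height $y_0/|n|$, where $y_0$ is fixed with $K_{ir}(2\pi y_0)\neq0$.

For $c_n$, take $g_0=n(\Re z_0)a(\Im z_0)$ and $h_s=\left(\begin{smallmatrix}\cos s&\sin s\\-\sin s&\cos s\end{smallmatrix}\right)$. With $w=(1-T)/(1+T)$ we have
\[
F\big(g_0h_sa(1/T)\big)=\Big(\frac{\Im z_0}T\Big)^{k/2}(1-w)^k\sum_{j\geq0}c_jw^je^{i(2j+k)s}.
\]
Choose $T=2n+k$, so that $|w|^n\asymp1$, and integrate against $e^{-iTs}$ over $[0,\pi]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{horo}]
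Put $t=Ts$ and write $gn(Ts)=ga(T)\,n(s)\,a(1/T)$. Modulo $\Gamma$, the element $ga(T)$ lies in a fixed compact set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lfun}]
We may assume that $T=|t|$ is large and that the central value is non-zero. Let $\mathbf T$ be the torus $E^\times/\Q^\times$. Let $\Sigma$ consist of $\infty$ and the primes dividing the level, the discriminant of $E$ or $\mathfrak c$.

We use the following consequence of the theorems of Tunnell, Saito and Waldspurger \cite{Tu,Sa,Wa}. There is a quaternion algebra $B\supset E$, split outside $\Sigma$, such that $\pi$ transfers to a cuspidal representation $\pi^B$ of $PB^\times$ and none of the local forms
\[
I_p(\varphi_p)=\int_{\mathbf T(\Q_p)}\langle\pi_p^B(g)\varphi_p,\varphi_p\rangle\chi_p(g)\,dg\qquad(p\in\Sigma)
\]
vanishes identically. For factorizable $\varphi\in\pi^B$, with the standard unramified components outside $\Sigma$,
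\begin{equation}\label{wald}
\Big|\int_{\mathbf T(\Q)\backslash\mathbf T(\A_\Q)}\varphi(g)\chi(g)\,dg\Big|^2=c_B\,L^\Sigma(\tfrac12,\pi_E\otimes\chi)\prod_{p\in\Sigma}I_p(\varphi_p).
\end{equation}
Here $c_B>0$ does not depend on $\chi$, and $L^\Sigma$ omits the Euler factors at $\Sigma$; the finite ones among these are bounded. For large $T$ the algebra $B$ is split at infinity.

At a finite $p\in\Sigma$, the character $\chi_p$ varies in a compact set and $I_p$ is continuous in $\chi_p$. So we can arrange that $I_p(\varphi_p)\gg1$ at all these primes, with $B$ and the $\varphi_p$ taken from a finite list.

At infinity we translate a fixed vector, as in \cite{MV}. Identify $PB^\times(\R)$ with $\mathrm{PGL}_2(\R)$ so that the identity component $(h_s)$ of $\mathbf T(\R)$ does not fix $0$. Then $\chi(h_s)=e^{-i\lambda Ts}$, where $\lambda\neq0$ is fixed up to sign. Take $\varphi_\infty=\pi_\infty(a(1/T))\varphi_0$, with $\varphi_0$ a unit vector of weight $k$ or $-k$. The other component of $\mathbf T(\R)$, if there is one, interchanges positive and negative weights, so it contributes nothing to $I_\infty$. Up to a constant factor,
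\[
T\,I_\infty(\varphi_\infty)=\int\big\langle\pi_\infty\big(a(T)h_{x/T}a(1/T)\big)\varphi_0,\varphi_0\big\rangle e^{-i\lambda x}dx,
\]
where $x/T$ runs over $\R$, or over a period centered at $0$.

The matrix inside tends to $n(Q(0)x)$ as $T\to\infty$, and its upper right entry is $\gg|x|$ in modulus. The integrand is therefore $O((1+|x|)^{-k})$. By dominated convergence the integral tends to
\[
\int_\R\big(1\mp iQ(0)x/2\big)^{-k}e^{-i\lambda x}dx,
\]
which is non-zero for one of the two choices of $\varphi_0$. Thus $I_\infty(\varphi_\infty)\gg1/T$.

The quotient $\mathbf T(\Q)\backslash\mathbf T(\A_\Q)$ is compact. Hence the period in \eqref{wald} is a linear combination, with bounded coefficients, of a bounded number of integrals \eqref{period}. The functions and the congruence lattices involved come from a finite list. These lattices have spectral gap at least $\frac3{16}$, by Selberg's theorem and the Jacquet--Langlands correspondence, so Theorem~\ref{main} holds for them with an absolute $\delta$. We conclude that
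\[
L(\tfrac12,\pi_E\otimes\chi)\ll T\cdot T^{-\frac13-2\delta}.\qedhere
\]
\end{proof}

\end{document}
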